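# Three-partite vertex model and the classification of closed three-strand braids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how much of a three-strand braid is remembered by vertex models of arbitrary spin. With a boundary field, the partition functions of the $SU(2)$ model determine the braid up to conjugacy and reversal. It follows that the HOMFLY-PT polynomials in symmetric colors form a complete invariant of knots and links of braid index at most three, up to reversing all orientations. The proof passes to a limit of large spin in which the braid word becomes a periodic chain, and reconstructs the chain from its response to one and two defects.

## 1. Introduction

Solvable lattice models give representations of braid groups, and suitable traces of these representations are link invariants [2, 3]. Dhara, Kaul, Ramadevi and Singh [4] treated vertex models with two spins. Kassenova, Tsyba, Razina and Myrzakulov [1] considered three spins on three strands, proposed a trace formula $\alpha_{j_1,j_2,j_3}$, and took the knot $5_2$ as their example. For symmetric representations of $SU(N)$, the invariants of three-strand braids were expressed through $U_q(sl_2)$ Racah matrices in [5, 6].

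These works compute the invariants without deciding which links they distinguish. Closed three-strand braids were classified topologically by Birman and Menasco [8], following Murasugi [7]. The ordinary polynomials do not reproduce this classification. Birman [9] found distinct closed three-strand braids with the same Jones and HOMFLY-PT polynomials, and Kanenobu [10] studied similar coincidences for the Kauffman polynomial. Murakami [11] obtained stronger invariants by cabling. Stoimenow [12] showed that only finitely many such links share a Jones polynomial. To our knowledge, the colored polynomials were not known to classify these links.

Our aim is to prove that they do. A knot admits only one spin on its three strands, so we use only $j_1=j_2=j_3=j$, a choice available for every braid. Let $\rho_j$ be the standard $U_q(sl_2)$ representation of $B_3$ on $V_j^{\otimes3}$, normalized to fix the highest vector, and put

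$$\mathcal Z_j(\beta;u)=\operatorname{Tr}\big[h_j(u)^{\otimes3}\rho_j(\beta)\big],\qquad h_j(u)=\operatorname{diag}(1,u,\dots,u^{2j}).$$

At $u=q$ this is the trace in $\alpha_{j,j,j}$, up to normalization. We keep $q$ and the field $u$ as independent variables. Write $\beta^{\rm rev}$ for the word $\beta$ read backwards. Its closure is that of $\beta$ with all orientations reversed.

**Theorem 1.** *For $\beta,\beta'\in B_3$, one has $\mathcal Z_j(\beta;u)=\mathcal Z_j(\beta';u)$ for all $j$ if and only if $\beta'$ is conjugate to $\beta$ or to $\beta^{\rm rev}$.*

Let $H_r(A,q)$ be the HOMFLY-PT invariant with every component colored by the $r$-th symmetric power.

**Theorem 2.** *Two oriented links of braid index at most three have the same $H_r$ for all $r$ if and only if they are isotopic, possibly after reversing all components of one of them.*

Both families of invariants are unchanged by reversal, because the braid generators are symmetric matrices in suitable weight bases. Only the "only if" parts need proof.

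Several tools come from earlier work. Large-color expansions are studied in [15]. The Gaussian transform below is of the kind used for three-manifold invariants in [16, 17]. The simple pole in Lemma 3 is the phenomenon behind the admissible series of [18]. The left-right ambiguity met in Section 3 also occurs in string reconstruction [19].

Section 2 derives the large-spin limit. Section 3 reconstructs the braid word and proves both theorems.

## 2. Vertex model & R-matrix

***a. Braid matrices.*** Put $r=2j$ and $X=-q^{-r}$. Write $(a)_k=\prod_{i=0}^{k-1}(1-aq^i)$ and $(a,b)_k=(a)_k(b)_k$. The braiding acts on the component of spin $r-k$ in $V_j\otimes V_j$ by

$$\lambda_k=X^kq^{k(k-1)/2}.$$

For $m\le r$, the highest vectors of spin $3j-m$ in $V_j^{\otimes3}$ form a representation of dimension $m+1$. Let $T_m$ be its character. The coefficient of $u^m$ in $\mathcal Z_j$ is $T_0+\dots+T_m$.

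The recoupling coefficients are normalized $q$-Racah polynomials [13]. Explicitly, in a suitable basis,

$$\sigma_1=\Lambda=\operatorname{diag}(\lambda_k),\qquad \sigma_2=M\Lambda M^{-1},\qquad M_{kl}=P_k(l)W_l,$$

where $0\le k,l\le m$ and

$$P_k(l)=\sum_{i\ge0}\frac{(q^{-k},X^2q^{k-1},q^{-l},X^2q^{l-1})_i}{(q,-X,q^{-m},-X^3q^{m-1})_i}\,q^i,\tag{1}$$

$$W_k=\frac{1-X^2q^{2k-1}}{1-X^2/q}\,\frac{(X^2/q,\,q^{-m},\,-X^3q^{m-1})_k}{(q,\,X^2q^m,\,-q^{1-m}/X)_k}\Big(\frac q{X^2}\Big)^k.\tag{2}$$

Orthogonality and the terminating ${}_6\phi_5$ sum [14] give $M^2=(-X)^{-m}(X^2)_m^2/(-X)_m^2$.

These formulas are rational in $X$, so identities valid for all $r\ge m$ hold identically. The hypothesis of Theorem 1 therefore implies

$$T_m(\beta)=T_m(\beta')\ \text{ in }\mathbb Q(X,q)\quad\text{for all }m.\tag{3}$$

We assume only (3) until the last paragraph of Section 3. Inverting $X$ and $q$ fixes $M$ and inverts $\Lambda$, so (3) also holds for the mirror braids.

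Let $\Delta=\sigma_1\sigma_2\sigma_1$. The full twist $\Delta^2$ acts by $\delta_m=(-X)^{3m}q^{m(m-1)}$. Since $\Delta$ conjugates $\sigma_1$ to $\sigma_2$, it equals $MD$ with $D$ diagonal. Both $\Delta^2$ and $M^2$ are scalar, so $MD$ is proportional to $D^{-1}M$. The row $k=0$ of $M$ has no zero entry, so $D$ is scalar. Hence

$$\Delta^{-1}=\gamma_mM,\qquad \gamma_m=\pm\lambda_m^{-1}(-X)_m/(X^2)_m.$$

***b. Normal forms.*** Put $R=\sigma_1$ and $L=\sigma_2^{-1}$. By [7], every element of $B_3$ is conjugate to one of the following:

1. $\Delta^{2d}\sigma_1^{-k}\sigma_2^{-1}$, with $k=1,2,3$;
2. $\Delta^{2d}\sigma_1^k$, with $k\in\mathbb Z$;
3. $\Delta^{2d}w$, with $w$ a positive word containing both $R$ and $L$.

The character $T_1$ is the reduced Burau trace, and at $X=1$ it is the trace in $SL_2(\mathbb Z)$. Its absolute value there is $<2$, $=2$ or $>2$ in the three cases respectively, so (3) preserves the type.

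In type 1 the exponent sum $\varepsilon$ determines the class, and $\beta^6=\Delta^{2\varepsilon}$. Thus $T_m$ is zero or a monomial of degree $m\varepsilon/2$ in $X$. For even $\varepsilon$ we have $T_1|_{X=1}=\pm1$. For odd $\varepsilon$ the element $\beta^2$ is central, so the three-dimensional trace $T_2$ is nonzero. In both cases $\varepsilon$ is determined.

In type 2, $T_2=X^{6d}q^{2d}(1+X^k+X^{2k}q^k)$ determines $d$ and $k$.

In type 3, write $w=\prod_{i=1}^sR^{n_i-3}L$. We call $i\in\mathbb Z/s$ a *site* and $n_i\ge3$ its *level*. We must recover $d$, and the cyclic sequence $(n_i)$ up to reflection. From $L=\sigma_1\Delta^{-1}\sigma_1$ we get

$$T_m(\beta)=\delta_m^d\gamma_m^s\,\Sigma_m,\qquad \Sigma_m=\sum_{k_1,\dots,k_s=0}^m\ \prod_i\lambda_{k_i}^{n_i-1}W_{k_i}P_{k_i}(k_{i+1}).\tag{4}$$

**Lemma 1.** *Fix $0<q<1$ and $X>0$ with $X^2\notin q^{\mathbb Z}$. As $m\to\infty$, $\Sigma_m$ has an asymptotic expansion in $\eta=q^m$, obtained by expanding each summand at $\eta=0$ and summing over all $k_i\ge0$.*

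*Proof.* Below, $C$ denotes constants independent of $m$ and the indices. For $k,l\le m$, formula (2) gives $|W_k|\le C^{k+1}$. The $i$-th term of (1) has modulus at most

$$Cq^{i^2/2-(k+l-m)i}\le Cq^{-(k^2+l^2)/4},$$

because $k+l-m\le\min(k,l)$. Since $n_i\ge3$, a summand of (4) with $\max k_i=k$ is bounded by $B_k=C^{k+1}q^{k^2/2}$.

As a function of $\eta$, the summand is holomorphic and obeys the same bound on $|\eta|\le\epsilon q^{2k}$, for a fixed small $\epsilon>0$. Regard it as zero when $m<k$. Its Taylor remainder of order $J$ at $\eta=q^m$ is at most $(J+2)B_k(2\eta/\epsilon q^{2k})^J$. This follows from Cauchy's estimates if $2\eta\le\epsilon q^{2k}$. Otherwise, bound the summand and its Taylor polynomial separately. The sum of these remainders is $O(\eta^J)$. ∎

The limit of $\Sigma_m$ is $\prod_i\sum_k\lambda_k^{n_i-1}W_k|_{\eta=0}$, which tends to $1$ as $X\to0$. For small $X$, therefore,

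$$|T_m(\beta)|\asymp X^{(3d-s)m}q^{(2d-s)m(m-1)/2}.$$

So (3) determines $d$ and $s$. The mirror braid is conjugate to $\Delta^{-2d}w^*$, where $w^*$ is $w$ with $R$ and $L$ exchanged. Hence the number of letters $R$, and with it $\sum n_i$, is determined too. From now on, primes refer to the word $w'$ of $\beta'$.

***c. Limit of large spin.*** Put

$$t=1/X,\qquad y=X^3q^m,\qquad x=Xq^k,\qquad \bar x=q/x,\qquad \tau=x+\bar x.$$

In (2), reverse the order of the factors in $(X^2/q)_k$, $(q^{-m})_k$ and $(-q^{1-m}/X)_k$, and use $(a)_k=(a)_\infty/(aq^k)_\infty$. This gives

$$W_k=\frac{\lambda_k(x-\bar x)\,\omega(\tau)}{(X-q/X)\,\omega(X+q/X)},\qquad \omega(\tau)=\frac{(qtx,\,qt\bar x,\,t^2yx,\,t^2y\bar x)_\infty}{(-tyx/q,\,-ty\bar x/q)_\infty}.\tag{5}$$

This expression vanishes for $k<0$. If $\tau'$ corresponds to $l$, then (1) becomes

$$K(\tau,\tau')=\sum_{i\ge0}\frac{y^i}{(q)_i}\prod_{a=0}^{i-1}\varrho(q^a),\qquad \varrho(v)=\frac{q\,(t^2-tv\tau/q+v^2/q)(t^2-tv\tau'/q+v^2/q)}{(t+v)(t^3y-v)(1+yv/q)}.\tag{6}$$

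Both $\omega$ and $K$ expand in $\mathbb Q(q)[\tau,\tau'][[t,y]]$.

The polynomials $U_a(\tau)=(x^a-\bar x^a)/(x-\bar x)$, $a\ge1$, form a basis. For $1\le p<n/2$, define a linear functional by

$$E_{n,p}[U_a]=q^{\frac{a-1}2-\frac{a^2-1}{2n}}\,\frac{\sin(2\pi pa/n)}{\sin(2\pi p/n)}.\tag{7}$$

A *configuration* is a sequence $I=(p_i)$ with $1\le p_i<n_i/2$. Its *defects* are the sites with $p_i\ne1$. They can occur only at *active* sites, those with $n_i\ge5$. The configuration without defects is denoted $\varnothing$. Set

$$Z_I=\Big(\bigotimes_iE_{n_i,p_i}\Big)\Big[\prod_i\omega(\tau_i)K(\tau_i,\tau_{i+1})\Big].\tag{8}$$

This is a series in $t,y$ with constant term $1$. Its coefficients are rational functions of a fixed root of $q$.

**Proposition 2.** $Z_\varnothing=Z'_\varnothing$.

*Proof.* Take $X=q^{3/4-N}$ with $N$ a large integer, and put $z=q^{-1/2}x=q^\kappa$. Then $\kappa$ runs over $\frac14+\mathbb Z$, and $\lambda_k=q^{\kappa^2/2}q^{-(N-1/4)^2/2}$. Apply Lemma 1 and (5), and cancel the factors depending only on $s$ and $\sum n_i$. Each coefficient of $y$ in

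$$\sum_{\kappa_i\in\frac14+\mathbb Z}\ \prod_iq^{n_i\kappa_i^2/2}(z_i-z_i^{-1})\,\omega(\tau_i)K(\tau_i,\tau_{i+1})\tag{9}$$

is then the same for $w$ and $w'$ at $t=q^{N-3/4}$.

Each such coefficient is holomorphic near $t=0$, since $|(qtx,qt\bar x)_\infty|\le C^{|\kappa|+1}q^{-\kappa^2/2}$ and $n_i\ge3$. Letting $N\to\infty$ shows that (9) is the same formal series in $t,y$ for both words.

Let $q=e^{-h}$ and $\Theta_n[P]=\sum_\kappa q^{n\kappa^2/2}(z-z^{-1})P(\tau)$. Poisson summation gives

$$\Theta_n[U_a]=-4\sqrt{\frac{2\pi}{nh}}\;q^{\frac{a-1}2-\frac{a^2}{2n}}\sum_{p\ge1}e^{-2\pi^2p^2/(nh)}\sin\frac{\pi p}2\,\sin\frac{2\pi pa}n.$$

Thus $\Theta_n[U_a]/\Theta_n[1]-E_{n,1}[U_a]$ is exponentially small as $h\to0^+$. Dividing (9) by its constant term shows that every coefficient of $Z_\varnothing-Z'_\varnothing$ is exponentially small. A rational function of a root of $q$ with this property is zero. ∎

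## 3. Three-partite vertex model

***a. Classical action.*** We now expand formally at $q=e^{-h}$. Put $z=e^{2\pi{\rm i}p/n+\chi}$, so that $\tau=z+z^{-1}$ at $h=0$. Define

$$f(\tau)=1-t\tau+t^2,\qquad F_{n,p}=-\tfrac n2\chi^2-\operatorname{Li}_2(tz)-\operatorname{Li}_2(t/z).$$

Since $z\neq\pm1$ at $\chi=0$, we may use $\tau$ as the local coordinate.

**Lemma 3.** *The series $h\log Z_I$ lies in $\mathbb C[[h,t,y]]$. Its value $S_I$ at $h=0$, called the action, is the formal critical value of*

$$\sum_i\big(F_{n_i,p_i}(\tau_i)+V_1(\tau_i)+V_2(\tau_i,\tau_{i+1})\big).\tag{10}$$

*Here $V_1$ and $V_2$ do not depend on $w$ or $I$, the function $V_2$ is symmetric, and*

$$V_1=O(y),\qquad V_2=-\frac y{1+t}f(\tau)f(\tau')+O(y^2).$$

*Proof.* The identity $\log(a)_\infty=-\sum_{k\ge1}a^k/(k(1-q^k))$ shows that $h\log\omega$ is regular at $h=0$. It supplies the dilogarithms and $V_1$.

For $K$, replace the explicit factor $y^i$ in (6) by $\epsilon^i$, and let $\mathsf D$ be the shift $\epsilon\mapsto q\epsilon$. Then

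$$1-\frac{\mathsf DK}K=\epsilon\,\frac{\varrho(\mathsf D)K}K.$$

The coefficients of $\varrho(v)$ in $t,y$ are Laurent polynomials in $v,q$. Each $\mathsf D^aK/K$ is a product of shifts of $(\mathsf DK/K)^{\pm1}$. Induction on the degree in $\epsilon$ shows that $\mathsf DK/K$ is regular at $h=0$. Hence so are $(\mathsf D-1)\log K$ and $h\log K$. The term $i=1$ of (6) gives the stated term of $V_2$.

Finally, (7) is a formal Gaussian integral of variance $h/n$:

$$E_{n,p}[P]=\frac{\exp\big(\frac h{2n}\partial_\chi^2\big)\big[(z-z^{-1})P\big]}{z-z^{-1}}\bigg|_{\chi=0}.$$

In the Feynman expansion of $\log Z_I$, a connected graph with $b$ loops is $O(h^{b-1})$. The leading terms of the trees sum to $h^{-1}$ times the critical value. ∎

**Lemma 4.** *The series $e^{S/h}$, for distinct $S\in\mathbb C[[t,y]]$ without constant term, are linearly independent over $\mathbb C[[h,t,y]]$.*

*Proof.* Take a shortest relation $\sum_aY_ae^{S_a/h}=0$ with all $Y_a\ne0$. Apply $h\partial$, where $\partial$ is $\partial_t$ or $\partial_y$, and eliminate the first term. Minimality gives

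$$h(Y_1\partial Y_2-Y_2\partial Y_1)+Y_1Y_2\,\partial(S_2-S_1)=0.$$

The lowest power of $h$ yields $\partial(S_2-S_1)=0$ for both derivatives, a contradiction. ∎

Let $\tau_{n,p}(t)$ be the critical point of $F_{n,p}$. Put $f_{n,p}=f(\tau_{n,p})$ and $g_{n,p}=-1/\partial_\tau^2F_{n,p}(\tau_{n,p})$. We omit the index $p$ when $p=1$.

**Lemma 5.** *These functions extend real-analytically to all $t\in\mathbb R$, and:*

1. *As $t\to+\infty$, $f_n\sim t^{4-n}$, while $f_{n,p}\sim t^2$ for $p\ge2$.*
2. *The numbers $f_n(-1)$ are pairwise distinct.*
3. *$g_3=-(1+t)$ and $g_4=-1$. For $n\ge5$, $g_n(-1)\ne0$ and $-1<g_n(0)<0$.*

*Proof.* The critical equation is $z^n(1-t/z)=1-tz$. With $\tau=2\cos\theta$ it reads

$$t=\psi_n(\tau):=\frac{\sin(n\theta/2)}{\sin((n-2)\theta/2)}.$$

We have $\psi_3=\tau+1$, $\psi_4=\tau$ and $\psi_n=\tau-1/\psi_{n-2}$. By induction $\psi_n'\ge1$, so each component of the real line minus the poles maps diffeomorphically onto $\mathbb R$. This gives the continuation. The zero $2\cos(2\pi/n)$ lies in the rightmost component.

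As $t\to+\infty$, the other branches have finite limits, whereas $z\sim t$ for $p=1$. The critical equation gives $f=(1-tz)^2z^{-n}$, proving (1). At $t=-1$ it becomes $(z+1)(z^{n-1}-1)=0$. Thus $f_n(-1)=2+2\cos(2\pi/(n-1))$, proving (2).

Since $t\partial_tF_{n,p}=\log f$, differentiating the critical equation gives $g_{n,p}=-f_{n,p}/\psi_n'(\tau_{n,p})$. For $n\geq5$ the recursion gives $\psi_n'(\tau_n(0))>1$. This proves (3). ∎

At $y=0$ we have $t\partial_tS_I=\sum_i\log f_{n_i,p_i}$. Therefore $S_I-S_\varnothing$ determines $\prod_if_{n_i,p_i}/f_{n_i}$. The growth of this product at $+\infty$ and its derivative at $0$ determine

$$\mu(I)=\sum_{\rm defects}(n_i-2),\qquad \nu(I)=\sum_{\rm defects}\Big(2\cos\frac{2\pi}{n_i}-2\cos\frac{2\pi p_i}{n_i}\Big).$$

A defect of level $n$ contributes at least $\nu_n=2\cos\frac{2\pi}n-2\cos\frac{4\pi}n$ to $\nu$, with equality only for $p=2$. The positive numbers $\nu_n$ strictly decrease for $n\ge5$. We obtain three facts.

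- **(T0)** If $\mu=0$, there is no defect.
- **(T1)** If $\mu=n-2$ and $\nu\le\nu_n$, there is exactly one defect, of level $n$ and with $p=2$. Indeed, every defect has level at most $n$, so contributes at least $\nu_n$.
- **(T2)** Suppose $\mu=n+\tilde n-4$, $\nu=\nu_n+\nu_{\tilde n}$, and some defect has level $n$. Then there are exactly two defects, of levels $n,\tilde n$, both with $p=2$. To see this, remove the given defect and apply (T1).

***b. Matching of defects.*** A set of active sites will denote the configuration with $p=2$ on that set and $p=1$ elsewhere. Put

$$c_i=S_{\{i\}}-S_\varnothing,\qquad c_{ij}=S_{\{i,j\}}-S_{\{i\}}-S_{\{j\}}+S_\varnothing.$$

By (T1), $c_i$ determines $n_i$.

**Proposition 6.** *The multisets $\{c_i\}$ and $\{c'_i\}$ coincide. For distinct active sites $i,j$ of $w$, there are distinct active sites $i',j'$ of $w'$ with*

$$c_i=c'_{i'},\qquad c_j=c'_{j'},\qquad c_{ij}=c'_{i'j'}.$$

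*Proof.* We create defects by continuing $q$ once around the origin. This $\mathbb C$-linear automorphism fixes $\omega$ and $K$, and multiplies (7) by

$$\phi(a)=(-1)^{a-1}e^{-\pi{\rm i}(a^2-1)/n}.$$

The function $\phi$ is even and $n$-periodic. Expanding $\phi(a)\sin(2\pi pa/n)$ in sines shows that $E_{n,p}$ is sent to a combination $\sum_{\tilde p}\Phi_n(p,\tilde p)E_{n,\tilde p}$ with complex coefficients.

Completing the square gives

$$\hat\phi(b):=\sum_{a\bmod n}\phi(a)e^{2\pi{\rm i}ab/n}=(-1)^be^{\pi{\rm i}b^2/n}\hat\phi(0),$$

and $\hat\phi(0)\neq0$ because $\phi\ne0$. Up to nonzero row and column factors, $\Phi_n(p,\tilde p)$ equals $\hat\phi(p-\tilde p)-\hat\phi(p+\tilde p)$, and hence equals $\sin(2\pi p\tilde p/n)$. In particular, its first row and column have no zeros. The ratios

$$\kappa_n(p,\tilde p)=\frac{\Phi_n(p,\tilde p)\Phi_n(1,1)}{\Phi_n(p,1)\Phi_n(1,\tilde p)}$$

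equal $1$ when either argument is $1$, while

$$\kappa_n(2,2)=\frac{\cos(4\pi/n)}{\cos(2\pi/n)}\ne1\qquad(n\ge5).$$

Consequently $Z_I$ is sent to $\sum_J\Phi(I,J)Z_J$, where

$$\Phi(I,J)=\Gamma\,\Gamma_1(I)\Gamma_2(J)\prod_i\kappa_{n_i}\big(p_i(I),p_i(J)\big).\tag{11}$$

Here $\Gamma=\prod_i\Phi_{n_i}(1,1)\neq0$. The nonzero factors $\Gamma_1,\Gamma_2$ depend only on the pairs $(n,p)$ of the defects, and equal $1$ on $\varnothing$.

Call a pair of complex vectors $(v,v')$ *balanced* if $\sum v_IZ_I=\sum v'_IZ'_I$. Balanced pairs form a vector space with three properties:

- Their coordinate sums agree, by taking constant terms.
- They remain balanced under $(\Phi,\Phi')$.
- They remain balanced on restriction to a given action, by Lemmas 3 and 4.

Let $v_0$ be the pair of indicator vectors of $\varnothing$, which is balanced by Proposition 2. In particular $S_\varnothing=S'_\varnothing$. Restricting $v_0\Phi$ to this action gives $\Gamma=\Gamma'$, by (T0).

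Let $c$ be the value $c_i$ or $c_i'$ at any active site, and put $\mathcal P_c=\{k:c_k=c\}$. Restrict $v_0\Phi$ to the action $S_\varnothing+c$. By (T1), the pair $v_1$ of indicator vectors of the singletons in $\mathcal P_c$ and $\mathcal P'_c$ is balanced. Thus $|\mathcal P_c|=|\mathcal P'_c|$, which is the first assertion.

Now take $c=c_i$. By (11), subtracting a multiple of $v_0\Phi$ from $v_1\Phi$ leaves a nonzero multiple of

$$J\longmapsto\Gamma_2(J)\sum_{k\in\mathcal P_c}\big(\kappa_{n_i}(2,p_k(J))-1\big).$$

This vanishes unless $J$ has a defect in $\mathcal P_c$. Restrict it to the action $S_{\{i,j\}}$. By (T2), we obtain the balanced pair $v_2(J)=|J\cap\mathcal P_{c_i}|$, where $J$ ranges over the two-element sets with this action and with levels $n_i,n_j$.

Apply $\Phi$ once more, subtract the corresponding multiple of $v_0\Phi$, and restrict to the action $S_\varnothing+c_j$. Taking coordinate sums of $v_2$ and of this last pair shows that

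$$\sum_J|J\cap\mathcal P_{c_i}|\qquad\text{and}\qquad\sum_J|J\cap\mathcal P_{c_i}|\,|J\cap\mathcal P_{c_j}|$$

are the same for both words. If $c_i\ne c_j$, the second sum counts the required pairs. If $c_i=c_j$, the difference of the sums counts them twice. The count is positive for $w$, and hence for $w'$. ∎

***c. Locality.*** Expand (10) about its critical point at $y=0$. Its critical value is a sum over trees. The vertices are Taylor coefficients of the site and bond terms, and an edge at site $i$ has weight $g_{n_i,p_i}$. Every vertex carries a factor $y$ or has valence at least three, so each order in $y$ is a finite sum.

A tree lifts to the periodic chain indexed by $\mathbb Z$, uniquely up to translation by $s$. Group the trees by the interval they span. Then $S_I$ is a sum over intervals modulo translation by $s$, and each term depends only on the labels $\alpha=(n,p)$ in its interval.

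A tree spanning $\rho\ge1$ bonds has a vertex on each of them. At order $y^\rho$ only the simple path is possible. The interval therefore contributes

$$\Big(\frac{-y}{1+t}\Big)^\rho t^{2\rho-2}f_{\alpha_0}\,g_{\alpha_1}\cdots g_{\alpha_{\rho-1}}\,f_{\alpha_\rho}+O(y^{\rho+1}).\tag{12}$$

**Lemma 7.** *Suppose $c_i=c'_{i'}$. Number the sites so that $i=i'=0$, using either direction on $w'$. Let $1\le\rho\le s-1$, and suppose $n_k=n'_k$ for $|k|<\rho$.*

1. *If the levels agree at one of $\pm\rho$, they agree at both.*
2. *If $n_k=n_{-k}$ for $0<k<\rho$, then $\{n_\rho,n_{-\rho}\}=\{n'_\rho,n'_{-\rho}\}$.*
3. *If the arms $0<k<\rho$ and $-\rho<k<0$ contain different numbers of threes, the levels agree at $\pm\rho$.*

*Proof.* Only intervals containing a lift of $0$ contribute to $c_0$. Through order $y^\rho$, they contain just one such lift. All their contributions to $c_0-c'_0$ cancel except those of $[0,\rho]$ and $[-\rho,0]$. By (12),

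$$G_+(f_{n_\rho}-f_{n'_\rho})+G_-(f_{n_{-\rho}}-f_{n'_{-\rho}})=0,\qquad G_\pm=\prod_{0<k<\rho}g_{n_{\pm k}}.$$

This gives (1). In (2) we have $G_+=G_-$, and the $f_n$ are linearly independent by Lemma 5(1). For (3), suppose both levels disagree. By Lemma 5(2) and 5(3), the order of each term at $t=-1$ is the number of threes in its arm. These orders must be equal. ∎

Call the words *equivalent* if their level sequences agree up to rotation and reflection. A *block* is a maximal run of threes. A *stretch* is an arc between consecutive active sites, and its length is its number of bonds. We need three consequences.

**(A)** *If the sequences agree on an interval $[i,j]$ with active ends $i<j$, and $c_i=c'_i$, $c_j=c'_j$, then the words are equivalent.*

Otherwise the maximal interval of agreement has fewer than $s$ sites. By Lemma 7(1), both $i$ and $j$ are its midpoint, which is impossible.

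**(B)** *Let $c_i=c'_{i'}$. Suppose that on one side of $i$ the first level other than $4$ is at distance $\ell$ and begins a block of size $b$. Suppose that on the other side the first level other than $4$ is at distance $\tilde\ell>\ell$. Then, for one direction on $w'$, the sequences agree through distance $\min(s-1,\max(\tilde\ell,\ell+b))$.*

Use Lemma 7(2) through distance $\ell$, and choose the direction there. At each later step in the stated range the first arm contains more threes, so Lemma 7(3) applies. If instead both sides reach a block at distance $\ell$, Lemma 7(2) gives agreement through $\ell$.

Call a stretch *short* if its length is less than $s/2$, or if it equals $s/2$ and there are exactly two active sites. At most one stretch is not short.

**(C)** *If $i,j$ are the ends of a short stretch, the sites $i',j'$ of Proposition 6 are the ends of a stretch with the same length and the same number of threes.*

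Only intervals containing lifts of both $i$ and $j$ contribute to $c_{ij}$. By (12), its order in $y$ is their cyclic distance. Apart from common nonzero factors, its leading coefficient is $\prod g_{n_k}$ over the interior of the shorter arc. For two arcs of equal length it is the sum of the two products, which have the same sign at $t=0$.

By Lemma 5(3), such a product has modulus $1$ at $t=0$ if the interior has no active site, and smaller modulus otherwise. In the former case it is $\pm(1+t)^b$, where $b$ counts the threes. Since $(1+t)^{b_1}+(1+t)^{b_2}$ determines $\{b_1,b_2\}$, this proves (C) in both situations.

***d. Reconstruction of the braid word.*** We can now finish the proof of Theorem 1. Active sites correspond to runs of at least two letters $R$, and blocks to runs of at least two letters $L$. By Proposition 6 and its mirror version, $w$ and $w'$ have the same number $k$ of active sites and the same number of blocks. Passing to mirror words if necessary, we may assume there are at most $k$ blocks.

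*Case 1: $k\le1$ and there are no blocks.* Both sequences have length $s$ and consist of fours, apart from at most one active site, whose level is the same in both. They are equivalent.

*Case 2: $k\ge2$ and a stretch of one word, say $w$, has no three.* If some such stretch is short, apply (C) and (A). Otherwise this stretch has length at least $s/2$, and the adjacent stretch is short and contains a three. Apply (B) at their common end. The sequences agree through distance at least $s/2$, and hence everywhere.

*Case 3: $k\ge1$ and every stretch of both words contains a three.* Each stretch then contains exactly one block, so

$$w=\prod_{l=1}^kR^{a_l}(LR)^{u_l}L^{b_l+1}(RL)^{v_l},\qquad a_l\ge2,\quad b_l\ge1,$$

up to rotation. The mirror words also fall under this case. Suppose that $w,w'$ are not equivalent.

Let $\ell_i^-$ and $\ell_i^+$ be the distances from an active site $i$ to the nearest three on its left and on its right. By (B), sites with equal $c$ have the same unordered pair $\{\ell^-,\ell^+\}$.

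Assume first that $k\ge2$. Take a short stretch from $i$ to $j$ and match it by (C), directing $w'$ from $i'$ to $j'$. By (A), the blocks of the two stretches have different positions. This forces

$$\ell'^{\,+}_{i'}=\ell_i^-\ne\ell_i^+,\qquad \ell'^{\,-}_{j'}=\ell_j^+.$$

The stretches have equal lengths and equal block sizes, so $\ell_i^++\ell_j^-=\ell_i^-+\ell_j^+$. Short stretches connect all active sites. Hence $\ell^+-\ell^-$ is the same nonzero number at each of them.

Direct $w$ so that this number is positive. For a short stretch from $i$ to $j$, the block of the matched stretch is then the nearer block of $i'$. By (B) it has the size of the nearer block of $i$, which lies in the preceding stretch. So all blocks of $w$ have the same size.

We have shown that $b_l$ and $u_l-v_{l-1}$ are independent of $l$. The mirror words show the same for $a_l$ and $v_l-u_l$. Thus $v_l-v_{l-1}$ is constant, and it vanishes by periodicity. Therefore

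$$w=\big(R^a(LR)^uL^{b+1}(RL)^v\big)^k,$$

which also holds trivially for $k=1$.

By symmetry $w'$ has this form too. Proposition 6 and its mirror version give the same $a$ and $b$, and (B) gives the same $\{u,v\}$. Exchanging $u$ and $v$ reverses the cyclic word. So the words are equivalent, a contradiction.

Rotating $w$ conjugates $\Delta^{2d}w$, and reflecting $w$ gives its reverse. Thus (3) implies that $\beta'$ is conjugate to $\beta$ or $\beta^{\rm rev}$. ∎

***e. Colored knot invariants.*** It remains to replace the field $u$ by the variable $A=q^{N/2}$. For a braid of exponent sum $\varepsilon$, the Reshetikhin–Turaev character expansion (see [6]) reads

$$H_r=(q^{1/2}/A)^{r\varepsilon}\sum_QD_Q(A)\,\chi_{r,Q}(\beta).\tag{13}$$

Here $Q$ runs over partitions of $3r$ with at most three rows. The character $\chi_{r,Q}$ belongs to the multiplicity space of $Q$, normalized by $\chi_{r,(3r)}=1$. The quantum dimension $D_Q$ is a nonzero function of $q$ times

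$$A^{-3r}\prod_{(a,b)\in Q}(1-A^2q^{b-a}).$$

Quantum Howe duality [20] identifies the multiplicity space with the zero weight space of the $U_q(sl_3)$-module of highest weight $(Q_1-Q_2,Q_2-Q_3)$. The channel $(2r-k,k)$ on strands $i,i+1$ becomes the component of spin $J=r-k$ for the $i$-th simple root. On it, $\sigma_i$ acts by

$$\lambda_k=(-1)^rq^{-r(r+1)/2}\cdot(-1)^Jq^{J(J+1)/2}.$$

So, up to a monomial depending only on $r$ and $\varepsilon$, the character depends only on this highest weight. It is also unchanged when the two coordinates of the weight are exchanged. Indeed, the diagram automorphism exchanges $\sigma_1$ and $\sigma_2$, as does conjugation by $\Delta$.

If $Q_3>0$, the character therefore already occurs at color $r-Q_3$. If $Q=(3r-m,m)$ with $m>r$, it occurs at color $2r-m$. The only new nontrivial characters at color $r$ are

$$\chi_{r,(3r-m,m)}=T_m|_{X=-q^{-r}},\qquad 1\le m\le r.$$

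Their dimensions $D_Q$ have the common factor $A^{-3r}(1-A^2/q)(A^2)_{2r}$. The quotients are polynomials $d_m(A^2)$ of degree at most $r-1$. They are linearly independent, since at $A^2=q^{m-3r}$ the polynomial $d_m$ is nonzero and $d_1,\dots,d_{m-1}$ vanish.

*Proof of Theorem 2.* Let the closures of $\beta,\beta'\in B_3$ have the same $H_r$ for all $r$, and assume $\varepsilon\le\varepsilon'$. If $\varepsilon=\varepsilon'$, induction on $r$ and the independence of the $d_m$ give (3), which finishes the proof.

Suppose $\varepsilon<\varepsilon'$. By (13), $H_1/D_{(1)}$ involves only $A^{-\varepsilon-2}$, $A^{-\varepsilon}$ and $A^{-\varepsilon+2}$. It equals $1$ at $A=q^{1/2}$ and $(-1)^\varepsilon$ at $A=q^{-1/2}$. Hence $\varepsilon'-\varepsilon$ is $2$ or $4$. In the latter case only $A^{-\varepsilon-2}$ occurs, and the two values force $\varepsilon=-2$. In these two cases take, respectively,

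$$(\beta_0,\beta_0')=(\sigma_1^{\varepsilon+1}\sigma_2^{-1},\ \sigma_1^{\varepsilon+1}\sigma_2),\qquad(\beta_0,\beta_0')=(\sigma_1^{-1}\sigma_2^{-1},\ \sigma_1\sigma_2).$$

These braids have exponent sums $\varepsilon,\varepsilon'$ and isotopic closures.

We show by induction on $r$ that $\beta$ has the characters of $\beta_0$, and $\beta'$ those of $\beta_0'$. Subtracting the instances of (13) cancels the characters of lower color. At $X=-q^{-r}$ this leaves

$$\Big(\frac{A^2}q\Big)^{r(\varepsilon'-\varepsilon)/2}\sum_{m=1}^rd_m\big(T_m(\beta)-T_m(\beta_0)\big)=\sum_{m=1}^rd_m\big(T_m(\beta')-T_m(\beta'_0)\big).$$

The left side is divisible by $A^{2r}$, while the right side has degree less than $r$ in $A^2$. Both sides vanish, and hence so does every difference.

Thus (3) holds for $(\beta,\beta_0)$ and for $(\beta',\beta_0')$. Up to reversal, both links are the common closure of $\beta_0$ and $\beta_0'$. ∎

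## 4. Conclusion

The three-partite trace formula, with a boundary field, determines every three-strand braid up to conjugacy and reversal. Its $SU(N)$ version determines the closure up to orientation among all links of braid index at most three. No assumption of positivity, alternation or fiberedness is needed. In particular, any two links in Birman's examples [9] that are distinct up to reversal are separated by some symmetric color.

Two further consequences are immediate. A closed three-strand braid is isotopic to its mirror image, up to reversal, exactly when $H_r(A,q)=H_r(A^{-1},q^{-1})$ for all $r$. Also, the Taylor coefficients of $H_r(q^{N/2},q)$ at $q=1$ are of finite type [21], so Vassiliev invariants distinguish any two such links that are not isotopic up to reversal.

The proof gives no bound on the color needed for a given pair. It also does not decide whether the colored Jones polynomials alone, that is, the single value $u=q$, already suffice.
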